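\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,amsfonts,hyperref}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sfg}{\mathsf{g}}
\newcommand{\sfS}{\mathsf{S}}
\newcommand{\rD}{\mathrm{D}}
\newcommand{\rK}{\mathrm{K}}
\newcommand{\bE}{\mathbf{E}}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title[Metrics without stable minimal submanifolds]{Operator-valued metrics without stable minimal submanifolds, stable harmonic maps or spurious consensus minima}
\author{Claude}
\date{Autonomous unpublished manuscript}

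\begin{abstract}
We determine which manifolds carry a Riemannian metric with no stable minimal submanifolds, or with no stable harmonic maps. A closed simply connected manifold $M$ of dimension other than four has a metric without stable $k$-varifolds if and only if $H_k(M;\F_p)=0$ for every prime $p$. A closed connected manifold, other than an exotic four-sphere, has a metric without nonconstant stable harmonic maps into or out of it if and only if it is $2$-connected. The metrics exist in every conformal class and come with lower bounds for the Morse index. Necessity is classical. Sufficiency follows from one construction, in which the metric operator is weighted by the exponential of a Morse function. We apply the construction to consensus on manifolds. Outside dimension four, simple connectivity is the only obstruction to a geodesic disagreement function without spurious local minima. Every $2$-connected closed manifold, again excepting exotic four-spheres, has an embedding for which the Kuramoto model synchronizes almost globally on all connected graphs.
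\end{abstract}
\maketitle

\section{Introduction}
This article takes up the following problem: given a closed manifold $M$, decide whether some Riemannian metric on $M$ makes every nontrivial critical point of area, or of energy, unstable, and if so produce the metric. There are well-known obstructions, since minimizing in a nonzero homology or homotopy class gives a stable critical point for every metric. We show that they are the only ones, except possibly in dimension four and, in the case of area, for manifolds that are not simply connected.

We use the notation of Nguyen \cite{Nguyen}. There a metric is an operator-valued function on a manifold embedded in an inner product space, Hessians are computed from directional derivatives of that function, and the function is a parameter that may be adapted to the problem. In \cite{Nguyen} the aim is fast computation. Here we adapt the metric operator so as to force negative eigenvalues of a Hessian.

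As an application, we answer the corresponding question for networks of agents moving on a manifold: on which manifolds can the geometry be chosen so that consensus is the only local minimum, whatever the network?

\subsection{Background}
Lawson and Simons \cite{LS} proved that a round sphere contains no stable varifolds of positive dimension and codimension, and they used the absence of stable currents to prove vanishing theorems for homology. For harmonic maps the analogous facts about $S^n$, $n\geq3$, are due to Xin \cite{Xin} and Leung \cite{Leung}. Howard and Wei \cite{HW} and Ohnita \cite{Ohnita} found the compact irreducible symmetric spaces that are neither the domain nor the target of a nonconstant stable harmonic map. Such a manifold must satisfy $\pi_1=\pi_2=0$. For a given metric this is not enough: the group $E_8$ is $2$-connected, but its bi-invariant metric is not on the list.

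Further examples come from curvature pinching \cite{Howard,Okayasu} and from inequalities for the second fundamental form of an isometric embedding \cite{LS,HW}. All these examples rest on symmetry or on a curvature hypothesis. To our knowledge, it has remained open whether the topological conditions alone are sufficient for the existence of a suitable metric.

\subsection{Second variation along flows}
The classical method sums the second variations along the flows of finitely many vector fields $U_a$ and shows that the sum is negative. At a critical point the first variation along any further field $W$ is zero, so it can be added to the sum at no cost. We choose $W$ to descend a Morse function $f$, and we make the metric grow quickly with $f$. Then $W$ alone shrinks every tangent plane away from the critical points of $f$. Near a critical point of index $j$, the fields $U_a$ translate in the $j$ descending directions. These translations compensate for the expansion of $k$-planes by $W$ precisely when $j>k$. When $j<k$, the field $W$ can be made to contract all $k$-planes. Only $j=k$ is left, and it can be avoided when the homology permits.

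\subsection{Consensus on manifolds}
Let agents $x_1,\dots,x_N\in M$ sit at the vertices of a connected graph with positive edge weights $w_{ij}$. They descend a disagreement function $\sum w_{ij}\psi(x_i,x_j)$, where $\psi$ is a power of the geodesic or the chordal distance \cite{SS,TAV}. The squared chordal distance on the circle gives the Kuramoto model. With this choice of $\psi$, consensus is known to be the only local minimum for every connected graph on spheres of dimension at least two \cite{MTG} and on many Stiefel manifolds \cite{MTG2,MB}. Markdahl \cite{Markdahl} showed that this fails when $M$ is not simply connected, and that it can also fail for particular geometries on simply connected manifolds.

\subsection{Notations}
Throughout, $M$ is a closed connected smooth manifold of dimension $n\geq2$, embedded in an inner product space $\cE$. We write $\rD_\xi$ for a directional derivative, $\F_p$ for the field with $p$ elements and $\EE$ for expectation. An \emph{exotic four-sphere} is a smooth homotopy four-sphere not diffeomorphic to $S^4$. The main symbols are collected below.
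\begin{center}
\begin{tabular}{c l}
\hline
Symbol & Concept\\
\hline
$\sfg_0$ & an arbitrary metric operator on $M$\\
$f$ & a Morse function on $M$\\
$j_k$ & the least index $\geq k$ of a critical point of $f$\\
$\sfg_\Lambda$ & the metric operator $e^{2\Lambda f}\sfg_0$\\
$\sfS_V$ & strain operator of a vector field $V$, Lemma \ref{lem:strain}\\
$\cB$, $I_{\sfg}$, $\kappa$ & cone of tensors, integrand and its weight, Definition \ref{def:integrand}\\
$L_V$ & derivative along the flow that $V$ induces on $\cB$\\
$\ell_V$ & the rate $L_V\log I_{\sfg_0}$\\
\hline
\end{tabular}
\end{center}

\subsection{Our contribution}
The main result, Theorem \ref{thm:index}, bounds from below the index of every critical point of several functionals for the metric $\sfg_\Lambda$, when $\Lambda$ is large. It holds for every $\sfg_0$ and every $f$, in every dimension. Choosing $f$ with few critical points gives the following.
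\begin{itemize}
\item[1.] If $M$ is simply connected and $n\neq4$, it has a metric without stable $k$-varifolds if and only if $H_k(M;\F_p)=0$ for all primes $p$ (Theorem \ref{thm:area}). In particular it always has a metric with no stable closed geodesic and no stable minimal hypersurface. Every homotopy sphere with $n\neq4$ has a metric with no stable minimal submanifold of any dimension between $1$ and $n-1$.
\item[2.] If $M$ is not an exotic four-sphere, it has a metric without nonconstant stable harmonic maps into or out of it if and only if $\pi_1(M)=\pi_2(M)=0$ (Theorem \ref{thm:harmonic}). Our index bound for maps into $M$ is optimal. There is a parallel sufficient condition for Yang--Mills connections.
\item[3.] If $n\neq4$ and $1<s<2$, there is a metric for which $\sum w_{ij}d(x_i,x_j)^s$ has no spurious local minimum on any connected graph if and only if $M$ is simply connected (Theorem \ref{thm:geodesic}).
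\item[4.] If $M$ is $2$-connected and not an exotic four-sphere, it has an embedding for which the Kuramoto model reaches consensus from almost every initial state, on every connected graph (Theorem \ref{thm:chordal}).
\end{itemize}
No curvature condition appears. The examples include the exotic spheres of Hitchin \cite{Hitchin}, which have no metric of positive scalar curvature. Our results do not bear on the conjecture in \cite{LS} about quarter-pinched metrics.

\subsection{Related works and outline}
Averaging second variations is the method of \cite{LS}, and it is also the method of \cite{MTG,MTG2,MB}. Weighting by the exponential of a Morse function, so that a problem localizes at the critical points, is the idea of Witten \cite{Witten}. Our local model is the instability of self-shrinkers under translations, as in Colding and Minicozzi \cite{CM}.

The closest earlier results we know are the following. White \cite{White} showed that the identity of $M$ is homotopic to maps of arbitrarily small energy if and only if $M$ is $2$-connected. That is a statement about infima, valid for every metric, and it does not exclude local minima. Elworthy and Rosenberg \cite{ER} deduced vanishing theorems for homotopy and homology from the moment stability of stochastic flows. Our Proposition \ref{prop:fields} can be read as a converse to their theorems, and we use their stochastic viewpoint in Section \ref{sec:consensus}. Franz and Trinca \cite{FT} studied stability in conformally round spheres under curvature pinching. Index bounds of a different kind, in terms of the topology of the submanifold, are proved in \cite{ACS,Caniato}.

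Section \ref{sec:ambient} contains the construction, and Section \ref{sec:example} works out its local model. We then recall what we need about Morse functions and treat minimal submanifolds, harmonic maps and consensus in turn. We end with the cases left open.

\section{Ambient metrics and second variations}\label{sec:ambient}
A \emph{metric operator} assigns smoothly to each $x\in M$ a positive-definite self-adjoint operator $\sfg(x)$ on $\cE$. It induces the Riemannian metric $|\xi|_{\sfg}^2=\langle\xi,\sfg\xi\rangle$, and every Riemannian metric arises in this way. Let $\Pi$ be the $\sfg$-orthogonal projection to the tangent space. By \cite[Theorem 1]{Nguyen}, the Levi-Civita connection is $\nabla_\xi V=\rD_\xi V+\Gamma(\xi,V)$, where
\[
\Gamma(\xi,\eta)=-(\rD_\xi\Pi)\eta+\Pi\sfg^{-1}\rK(\xi,\eta),
\]
and $\rK$ satisfies, for tangent vectors $\xi,\eta,\zeta$,
\[
2\langle\zeta,\rK(\xi,\eta)\rangle=\langle\zeta,(\rD_\xi\sfg)\eta\rangle+\langle\zeta,(\rD_\eta\sfg)\xi\rangle-\langle\xi,(\rD_\zeta\sfg)\eta\rangle .
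\]

\begin{lemma}\label{lem:strain}
Let $V$ be a vector field with flow $\phi_s$, and let $\sfS_V$ be the $\sfg$-self-adjoint part of $\nabla V$. Then
\begin{equation}\label{eq:strain}
\frac12\frac{d}{ds}\Big|_{s=0}|d\phi_s\xi|^2_{\sfg}=\langle\xi,\sfg\,\rD_\xi V\rangle+\frac12\langle\xi,(\rD_V\sfg)\xi\rangle=\langle\xi,\sfg\,\sfS_V\xi\rangle .
\end{equation}
At a zero of $V$, $\sfS_V$ is the self-adjoint part of the linearization of $V$. Replacing $\sfg$ by $e^{2\Lambda f}\sfg$ adds the scalar $\Lambda\rD_Vf$ to $\sfS_V$.
\end{lemma}
\begin{proof}
The first equality is the product rule. For the second, $\Pi(\rD_\xi\Pi)\Pi=0$, so $(\rD_\xi\Pi)V$ is $\sfg$-orthogonal to $\xi$, while $2\langle\xi,\rK(\xi,V)\rangle=\langle\xi,(\rD_V\sfg)\xi\rangle$. The last two statements are read off the middle expression in \eqref{eq:strain}.
\end{proof}

The functionals we study all have one of three forms.

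\begin{definition}\label{def:integrand}
An \emph{integrand} of weight $\kappa>0$ is one of the following functions $I_{\sfg}$ on a cone bundle $\cB$ over $M$.
\begin{itemize}
\item[$A_k$:] $\cB$ consists of the nonzero simple $k$-vectors $\xi$, $I_{\sfg}=|\xi|_{\sfg}$ and $\kappa=k$. Here $1\leq k\leq n-1$.
\item[$B_s$:] $\cB$ consists of the nonzero positive-semidefinite tensors $T\in S^2TM$, $I_{\sfg}=(\Tr_{\sfg}T)^{s/2}$ and $\kappa=s$. Here $s>1$.
\item[$C_q$:] $\cB$ consists of the products $\tau\otimes|\omega|$, with $\tau\in S^2(\Lambda^qT^*M)$ nonzero and positive-semidefinite and $\omega$ a nonzero $n$-vector. We set $I_{\sfg}=(\Tr_{\sfg}\tau)|\omega|_{\sfg}$ and $\kappa=n-2q$. Here $1\leq q<n/2$.
\end{itemize}
\end{definition}

In each case
\begin{equation}\label{eq:weight}
I_{\sfg_\Lambda}=e^{\kappa\Lambda f}I_{\sfg_0}.
\end{equation}
Diffeomorphisms act on $\cB$ by push-forward, so a vector field $V$ acts on functions on $\cB$ as a derivation $L_V$, linear in $V$. By Lemma \ref{lem:strain}, with $\sfS_V$, traces and pairings taken with respect to $\sfg_0$, the rate $\ell_V=L_V\log I_{\sfg_0}$ is
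\begin{equation}\label{eq:rate}
\Tr(\sfS_V|_\xi),\qquad s\,\frac{\langle\sfS_V,T\rangle}{\Tr T},\qquad\Tr\sfS_V-2\,\frac{\langle\sfS_V^{(q)},\tau\rangle}{\Tr\tau}
\end{equation}
in the three cases. The first is the trace over the plane of $\xi$. In the third, $\sfS_V^{(q)}$ is the derivation induced on $q$-forms, whose eigenvalues are sums of $q$ eigenvalues of $\sfS_V$. The functions $\ell_V$ and $L_V\ell_V$ are smooth and invariant under the scaling of $\cB$. As $\cB/\R_{>0}$ is compact, they are bounded.

\begin{definition}\label{def:config}
A \emph{configuration} is a measure $\nu$ on $\cB$ with $0<\int I_{\sfg}\,d\nu<\infty$. For a diffeomorphism $\phi$, put $\bE(\phi)=\int I_{\sfg}(\phi_*\xi)\,d\nu(\xi)$. We call $\nu$ \emph{stationary} if $\int L_VI_{\sfg}\,d\nu=0$ for every smooth vector field $V$. Its \emph{index} is the supremum of the dimensions of the spaces of vector fields on which the quadratic form
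\[
Q(V)=\int L_V^2I_{\sfg}\,d\nu
\]
is negative definite. A stationary configuration of index zero is \emph{stable}.
\end{definition}

The two integrals in the definition are the first and second derivatives of $\bE$ along the flow of $V$. Differentiation under the integral is allowed because the derivatives of $I_{\sfg}$ along the flow are bounded by multiples of $I_{\sfg}$.

For $0\leq j\leq n$, let $\sigma(j)$ be the maximum of \eqref{eq:rate} over a fibre of $\cB$ when $\sfS_V$ has the eigenvalue $1$ with multiplicity $j$ and the eigenvalue $-n$ with multiplicity $n-j$. Define
\begin{equation}\label{eq:m}
m=\min\{\,j-\sigma(j):\ f\text{ has a critical point of index }j\,\}.
\end{equation}

\begin{lemma}\label{lem:m}
For $A_k$ we have $m=j_k-k$. For $B_s$ we have $m=j_1-s$. For $C_q$ we have $m=2q$, provided $f$ has no critical point of index $n-2q,\dots,n-1$.
\end{lemma}
\begin{proof}
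The function $f$ has a maximum, so the index $n$ occurs and $j_k$ is defined.

For $A_k$, $\sigma(j)$ is the sum of the $k$ largest eigenvalues. Thus $j-\sigma(j)=j-k$ if $j\geq k$, and $j-\sigma(j)=n(k-j)\geq n$ if $j<k$.

For $B_s$, $\sigma(j)$ is $s$ times the largest eigenvalue. Thus $j-\sigma(j)=j-s$ if $j\geq1$, and it equals $ns>n$ if $j=0$.

For $C_q$, we have $\sigma(n)=n-2q$. If $j<n-2q$, then $\sigma(j)\leq j-n(n-j)+2qn$, and so $j-\sigma(j)\geq n(n-j-2q)\geq n>2q$.
\end{proof}

The next proposition is the key step. It is a pointwise statement that does not involve any configuration.

\begin{proposition}\label{prop:fields}
Fix $\sfg_0$, $f$, an integrand and $\varepsilon>0$. For every sufficiently large $\Lambda$ there are smooth vector fields $W,U_1,\dots,U_n$ such that $I=I_{\sfg_\Lambda}$ satisfies, everywhere on $\cB$,
\begin{gather}
L_WI+\sum_{a=1}^nL_{U_a}^2I\leq-(m-\varepsilon)I,\label{eq:upper}\\
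L_U^2I\geq-|b|^2I\qquad\text{for all }b\in\R^n,\ U=\sum_ab_aU_a.\label{eq:lower}
\end{gather}
\end{proposition}
\begin{proof}
Around a critical point $z$ of index $j$, take Morse coordinates $(x,y)\in\R^j\times\R^{n-j}$, so that
\[
f=f(z)-\tfrac12|x|^2+\tfrac12|y|^2 .
\]
The Hessian of $f$ and $\sfg_0(z)$ can be diagonalized simultaneously. After a linear change of coordinates preserving the form of $f$, we may therefore assume that the $x$-space and the $y$-space are $\sfg_0$-orthogonal at $z$. Put $\rho^2=|x|^2+|y|^2$, and choose $\delta>0$ so that the balls $\{\rho\leq2\delta\}$ around the critical points are defined and disjoint.

Let $W$ equal $x\cdot\partial_x-n\,y\cdot\partial_y$ on each ball $\{\rho\leq\delta\}$. Using cutoffs supported in the larger balls, patch it by convex combination with the negative $\sfg_0$-gradient of $f$. Then
\begin{equation}\label{eq:Wf}
\rD_Wf\leq-\rho^2\ \text{ on the balls }\{\rho\leq\delta\},\qquad\rD_Wf\leq-c<0\ \text{ elsewhere}.
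\end{equation}
By Lemma \ref{lem:strain} and the orthogonality above, the $\sfg_0$-strain of $W$ at $z$ has the eigenvalues used to define $\sigma(j)$. Hence
\begin{equation}\label{eq:lW}
\ell_W\leq\sigma(j)+C\rho\quad\text{over }\{\rho\leq\delta\}.
\end{equation}
Here and below $C$ denotes constants independent of $\Lambda$ and of the parameter $\theta$ introduced later.

Let $\chi$ be a smooth function with $0\leq\chi\leq1$, equal to $1$ near each critical point and supported in the balls $\{\rho<\delta\}$. On a ball around a critical point of index $j$, put $V_a=\chi\,\partial_{x_a}$ for $a\leq j$ and $V_a=0$ for $a>j$. Put $V_a=0$ outside the balls.

Let $t=\kappa\Lambda\geq1$. By \eqref{eq:weight}, for any vector field $V$,
\begin{equation}\label{eq:two}
\frac{L_VI}{I}=t\,\rD_Vf+\ell_V,\qquad\frac{L_V^2I}{I}=(t\,\rD_Vf+\ell_V)^2+t\,\rD_V\rD_Vf+L_V\ell_V .
\end{equation}
Take $V=\sum b_aV_a$ with $|b|=1$, and on a ball write $b'=(b_1,\dots,b_j)$. Then
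\[
\rD_Vf=-\chi\, b'\!\cdot x,\qquad\rD_V\rD_Vf=-\chi^2|b'|^2+(b'\!\cdot\partial_x\chi)\,\rD_Vf .
\]
Substituting in \eqref{eq:two} gives
\begin{equation}\label{eq:expand}
\Big|\frac{L_V^2I}{tI}-t(\rD_Vf)^2+\chi^2|b'|^2\Big|\leq C|\rD_Vf|+\frac Ct .
\end{equation}
Since $tu^2-C|u|\geq-C^2/4t$ for real $u$, we obtain
\begin{equation}\label{eq:low}
\frac{L_V^2I}{tI}\geq-1-\frac Ct .
\end{equation}
Now sum \eqref{eq:expand} over the standard basis of $\R^n$. Using $\sum_a(\rD_{V_a}f)^2=\chi^2|x|^2\leq\rho^2$ and $\chi^2\geq1-C\rho$, we find
\begin{equation}\label{eq:sum}
\sum_a\frac{L_{V_a}^2I}{tI}\leq t\rho^2-j+C\rho+\frac Ct\quad\text{over }\{\rho\leq\delta\}.
\end{equation}

Fix $\theta\in(0,1)$ with $n(1-\theta)\leq\varepsilon/2$, and set $U_a=\sqrt{\theta/t}\;V_a$. For large $t$, \eqref{eq:low} gives \eqref{eq:lower}. Over a ball, \eqref{eq:Wf}, \eqref{eq:lW}, \eqref{eq:two} and \eqref{eq:sum} give
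\begin{align*}
\frac1I\Big(L_WI+\sum_aL_{U_a}^2I\Big)&\leq\sigma(j)-\theta j-(1-\theta)t\rho^2+C\rho+\frac Ct\\
&\leq-m+\frac\varepsilon2+\frac{C}{(1-\theta)t}.
\end{align*}
Outside the balls the $U_a$ vanish, and the left side is at most $-ct+C$. Both bounds imply \eqref{eq:upper} when $t$ is large.
\end{proof}

\begin{theorem}\label{thm:index}
Fix a metric operator $\sfg_0$, a Morse function $f$ and an integrand, and define $m$ by \eqref{eq:m}. For every sufficiently large $\Lambda$, every configuration that is stationary for $\sfg_\Lambda=e^{2\Lambda f}\sfg_0$ has index at least $m$.
\end{theorem}
\begin{proof}
Choose $\varepsilon>0$ so that $[m-\varepsilon,m)$ contains no integer, and apply Proposition \ref{prop:fields}. Let $\nu$ be stationary, normalized by $\int I\,d\nu=1$. Consider the quadratic form $b\mapsto Q(\sum b_aU_a)$ on $\R^n$. By \eqref{eq:lower}, its eigenvalues are at least $-1$. Since $\int L_WI\,d\nu=0$, its trace is at most $-(m-\varepsilon)$ by \eqref{eq:upper}. It therefore has at least $m-\varepsilon$ negative eigenvalues, and so at least $m$. On the span of the corresponding eigenvectors, the map $b\mapsto\sum b_aU_a$ is injective and $Q$ is negative definite.
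\end{proof}

The threshold for $\Lambda$ does not depend on the configuration. One value of $\Lambda$ serves any finite list of integrands.

\section{An example}\label{sec:example}
The error terms above disappear in the local model. On $\R^j$ take $f=-|x|^2/2$, the Euclidean $\sfg_0$ and the integrand $A_k$. Then $I=e^{-t|x|^2/2}|\xi|$, and the stationary configurations are self-shrinkers, up to scale. With $W=x\cdot\partial_x$ and $U_a=t^{-1/2}\partial_{x_a}$,
\[
L_WI=(k-t|x|^2)I,\qquad L_{U_a}^2I=(tx_a^2-1)I .
\]
Hence $L_WI+\sum_aL_{U_a}^2I=(k-j)I$. A $k$-plane through the origin is destabilized by its $j-k$ normal translations, which is the number found in Lemma \ref{lem:m}.

\section{Morse functions with few indices}
We say that $M$ \emph{has no homology in degree $k$} if $H_k(M;\F_p)=0$ for every prime $p$. By universal coefficients, this means that $H_k(M;\mathbb Z)=0$ and $H_{k-1}(M;\mathbb Z)$ is torsion-free.

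\begin{proposition}\label{prop:morse}
Let $M$ be simply connected, and suppose $n\neq4$ or $M=S^4$. There is a Morse function on $M$ with no critical point of index $k$, simultaneously for all $k$ such that $M$ has no homology in degree $k$.
\end{proposition}
\begin{proof}
Let $n\geq6$. Smale \cite[Theorem 6.1]{Smale} gives a Morse function with exactly $b_k+\tau_k+\tau_{k-1}$ critical points of index $k$. Here $b_k$ is the Betti number and $\tau_k$ is the least number of generators of the torsion of $H_k(M;\mathbb Z)$. This number vanishes in the required degrees.

If $n=5$, then $M$ has a handle decomposition without handles of index $1$ or $4$, and $M=S^5$ when $H_2(M;\mathbb Z)=0$ \cite{Barden}. By Poincar\'e duality, $M$ has no homology in degree $2$ if and only if it has none in degree $3$, and in that case $M=S^5$.

If $n=2$ or $n=3$, then $M$ is a standard sphere, for $n=3$ by Perelman's theorem \cite{MT}. On a standard sphere we use a height function.
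\end{proof}

\section{Application to minimal submanifolds}
A nonzero $k$-varifold is a finite measure on the bundle of unoriented $k$-planes. Representing each plane by its two unit $k$-vectors, with equal weights, turns it into a configuration for $A_k$. Then $\bE(\phi)$ is the mass of the image varifold, and Definition \ref{def:config} gives the usual notions of stationarity and stability. For a closed minimal immersion, $Q(V)$ is the second variation of area in the direction of the normal part of $V$. Its Morse index is therefore at least the index of the configuration.

\begin{theorem}\label{thm:area}
Let $M$ be closed and simply connected, with $n\neq4$, and let $1\leq k\leq n-1$. The following are equivalent.
\begin{itemize}
\item[1.] $H_k(M;\F_p)=0$ for every prime $p$.
\item[2.] Some metric on $M$ has no nonzero stable $k$-varifold.
\item[3.] Every conformal class on $M$ contains such a metric.
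\end{itemize}
Moreover, every conformal class contains a single metric with the following property. Whenever $M$ has no homology in degrees $k,\dots,k+r-1$, every nonzero stationary $k$-varifold, and every closed $k$-dimensional minimal immersion, has index at least $r$.
\end{theorem}
\begin{proof}
Take $f$ from Proposition \ref{prop:morse}, and let $\sfg_0$ represent the conformal class. If $M$ has no homology in degrees $k,\dots,k+r-1$, then $j_k-k\geq r$. Theorem \ref{thm:index} and Lemma \ref{lem:m}, applied to $A_1,\dots,A_{n-1}$, prove the last assertion. The case $r=1$ shows that 1 implies 3, and 3 clearly implies 2.

That 2 implies 1 is classical \cite{LS}. For any metric, a nonzero class in $H_k(M;\F_p)$ contains a rectifiable cycle modulo $p$ of least mass \cite{Fleming,Federer}. Flows preserve the class, so the varifold of this cycle is nonzero and stable.
\end{proof}

\begin{corollary}
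A closed connected manifold of dimension $n\neq4$ has a metric with no nonzero stable varifold of any dimension $1,\dots,n-1$ if and only if it is a homotopy sphere.
\end{corollary}
\begin{proof}
A shortest noncontractible loop is a stable $1$-varifold, so such a manifold is simply connected. Now apply Theorem \ref{thm:area}, recalling that a simply connected homology sphere is a homotopy sphere.
\end{proof}

Thus the absence of stable minimal submanifolds does not distinguish smooth structures on spheres in these dimensions.

\begin{remark}
Theorem \ref{thm:index} also applies to explicit functions. On a complex flag manifold, a generic height function of an adjoint orbit is a Morse function with only even indices. Take it as $f$, and take as $\sfg_0$ any of the quotient metrics of \cite{Nguyen}. For large $\Lambda$, the metric $\sfg_\Lambda$ has no stable minimal submanifold of odd dimension.
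\end{remark}

\section{Application to harmonic maps and Yang--Mills connections}
Let $u:P\to M$ be a nonconstant harmonic map from a closed Riemannian manifold. Push the volume of $\{du\neq0\}$ forward by the tensor $\sum_i du(e_i)\otimes du(e_i)$, where the $e_i$ are orthonormal. This is a configuration for $B_2$, and $\bE(\phi)$ is twice the energy of $\phi\circ u$.

Let $u:M\to(P,h)$ be a nonconstant harmonic map, with $n\geq3$. Push the volume of $\{du\neq0\}$ forward by $u^*h\otimes|\omega|$, where $\omega$ is a unit $n$-vector. This is a configuration for $C_1$. By the change of variables formula, $\bE(\phi)$ is twice the energy of $u\circ\phi^{-1}$.

Both configurations are stationary, and $Q(V)$ is twice the Hessian of the energy on the variation field, which is $V\circ u$ or $-du(V)$. These fields depend linearly on $V$. So the Morse index of $u$ is at least the index of the configuration.

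\begin{theorem}\label{thm:harmonic}
Let $M$ be closed and connected, and not an exotic four-sphere. The following are equivalent.
\begin{itemize}
\item[1.] $\pi_1(M)=\pi_2(M)=0$.
\item[2.] For some metric, there is no nonconstant stable harmonic map from a closed manifold into $M$.
\item[3.] Every conformal class contains a metric for which there is no nonconstant stable harmonic map from a closed manifold into $M$, and none from $M$ into any Riemannian manifold.
\end{itemize}
If these hold and $\pi_j(M)$ is the first nonzero homotopy group, the metric in 3 can be chosen so that every nonconstant harmonic map into $M$ from a closed manifold has index at least $j-2$. No metric gives a larger bound.
\end{theorem}
\begin{proof}
Assume 1. Then $n\geq j\geq3$, and if $n=4$ then $M=S^4$. By the Hurewicz theorem, $M$ has no homology in degrees $1,\dots,j-1$. By Poincar\'e duality it has none in degrees $n-1$ and $n-2$. For the function of Proposition \ref{prop:morse}, Lemma \ref{lem:m} gives $m\geq j-2$ for $B_2$ and $m=2$ for $C_1$. Theorem \ref{thm:index} now gives 3 and the index bound. Clearly 3 implies 2.

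If $\pi_1(M)\neq0$, every metric has a closed geodesic minimizing energy in its homotopy class. If $\pi_1(M)=0$ and $\pi_2(M)\neq0$, every metric has a nonconstant harmonic two-sphere minimizing energy in its homotopy class \cite{SU}. So 2 implies 1.

Finally, if $\pi_j(M)\neq0$ with $j\geq2$, every metric has a nonconstant harmonic two-sphere of index at most $j-2$, by Micallef and Moore \cite{MM}.
\end{proof}

The same argument extends the theorem of Simons on Yang--Mills fields over round spheres \cite{BL}. Here we obtain only a sufficient condition.

\begin{proposition}
Let $M$ be closed and $4$-connected, with $n\geq5$. Every conformal class contains a metric for which every non-flat Yang--Mills connection, on any bundle with compact structure group, has index at least $4$.
\end{proposition}
\begin{proof}
Let $F^\alpha$ be the components of the curvature $F$ in an orthonormal basis of the Lie algebra. The tensor $\tau=\sum_\alpha F^\alpha\otimes F^\alpha$ defines a configuration for $C_2$. Up to a constant factor, $\bE(\phi)$ is the Yang--Mills energy of the connection pulled back by $\phi^{-1}$. Along the flow of $V$, identify the pulled-back bundles by parallel transport. The variation field is then $-\iota_VF$, which is linear in $V$. By duality, $M$ has no homology in degrees $n-4,\dots,n-1$. Apply Proposition \ref{prop:morse}, Lemma \ref{lem:m} and Theorem \ref{thm:index}.
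\end{proof}

\section{Application to consensus}\label{sec:consensus}
A \emph{network} is a finite connected graph with positive weights $w_{ij}$ on its edges, and sums over $ij$ run over the edges. A \emph{consensus} is a state with $x_1=\dots=x_N$. We first treat the geodesic distance $d_{\sfg}$.

\begin{theorem}\label{thm:geodesic}
Let $M$ be closed and connected, with $n\neq4$, and let $1<s<2$. The manifold $M$ is simply connected if and only if it has a metric $\sfg$ such that, for every network, every local minimum of
\[
\Psi(x_1,\dots,x_N)=\sum_{ij}w_{ij}\,d_{\sfg}(x_i,x_j)^s
\]
is a consensus. If $M$ is $2$-connected, such a metric exists also for $s=2$.
\end{theorem}
\begin{proof}
Let $M$ be simply connected, and take $f$ from Proposition \ref{prop:morse}. Then $j_1\geq2$, and $j_1\geq3$ if $M$ is $2$-connected. In both cases $m=j_1-s>0$ for $B_s$. Let $\sfg=\sfg_\Lambda$ be as in Theorem \ref{thm:index}.

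Suppose that $(x_i)$ is a local minimum and not a consensus. For each edge with $x_i\neq x_j$, choose a minimizing geodesic $\gamma_{ij}:[0,1]\to M$. There is at least one such edge. The tensors $\dot\gamma_{ij}\otimes\dot\gamma_{ij}$, with the measures $w_{ij}\,du$ on $[0,1]$, form a configuration for $B_s$. For $\phi$ near the identity, Jensen's inequality gives
\[
\bE(\phi)=\sum_{ij}w_{ij}\int_0^1|d\phi\,\dot\gamma_{ij}|_{\sfg}^s\,du\geq\Psi(\phi x_1,\dots,\phi x_N)\geq\Psi(x_1,\dots,x_N)=\bE(\mathrm{id}).
\]
So the configuration is stable, contrary to Theorem \ref{thm:index}.

The converse is the cycle obstruction of \cite{Markdahl}, which we recall. Let $\pi_1(M)\neq0$, let $r>0$ be smaller than the injectivity radius, and take a cycle with $N$ vertices and unit weights. Consider the open set of states whose consecutive distances are less than $r$ and whose geodesic polygon is noncontractible. On its boundary $\Psi\geq r^s$. Subdividing a noncontractible loop gives points of the set with $\Psi=O(N^{1-s})$. For large $N$, the minimum over the closure is therefore an interior point, and it is not a consensus.
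\end{proof}

For the chordal distance we must control pairs of distant points. We pass from tangent vectors to pairs by means of a stochastic flow.

\begin{theorem}\label{thm:chordal}
Let $M$ be closed and $2$-connected, and not an exotic four-sphere. Then $M$ is diffeomorphic to a real-analytic submanifold $M'$ of a Euclidean space with the following properties, for every network.
\begin{itemize}
\item[1.] At every critical point of $\Psi=\sum_{ij}w_{ij}|y_i-y_j|^2$ on $(M')^N$ that is not a consensus, the Hessian has a negative eigenvalue.
\item[2.] Let $\Pi$ be the orthogonal projection to the tangent space of $M'$. From almost every initial state, the solution of
\[
\dot y_i=\Pi(y_i)\sum_jw_{ij}(y_j-y_i)
\]
converges to a consensus.
\end{itemize}
\end{theorem}
\begin{proof}
By Whitney's theorem we may take $M\subset\cE$ to be real-analytic. Apply Proposition \ref{prop:fields} to $B_2$, with $f$ from Proposition \ref{prop:morse} and $\varepsilon=1/2$. As $m\geq1$, we obtain a metric $\sfg$ and an operator $\cL=L_W+\sum_aL_{U_a}^2$ with
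\begin{equation}\label{eq:contract}
\cL|\xi|_{\sfg}^2\leq-\tfrac12|\xi|_{\sfg}^2\qquad\text{for all }\xi\in TM .
\end{equation}
We use the same symbol $\cL$ when the vector fields act on $M$, or diagonally on a power of $M$.

Let $\Phi_t$ be the flow of the Stratonovich equation
\[
dX=W(X)\,dt+\sqrt2\sum_aU_a(X)\circ dB^a .
\]
We use the following standard facts for smooth fields on a compact manifold \cite[Chapter 4]{Kunita}. The $\Phi_t$ are smooth diffeomorphisms, continuous in $t$ in each $C^r$ norm. These norms have moments of all orders, locally uniformly in $t$. The induced motions on $TM$ and on $M\times M$ have generator $\cL$.

By It\^o's formula and \eqref{eq:contract}, $\EE|d\Phi_t\xi|_{\sfg}^2\leq e^{-t/2}|\xi|_{\sfg}^2$. Integrate this along a minimizing geodesic from $x$ to $y$. Since $d_{\sfg}$ is comparable to the chordal distance, we get $\EE|\Phi_tx-\Phi_ty|^2\leq Ce^{-t/2}|x-y|^2$. Fix $T$ with $Ce^{-T/2}\leq1/2$.

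For $F\in C^3(M,\cE)$ write $\delta F(x,y)=F(x)-F(y)$, and for $x\neq y$ define
\[
R(F)=\frac{\cL|\delta F|^2}{|x-y|^2}=\frac{2\langle\delta F,\delta(\cL F)\rangle+2\sum_a|\delta(\rD_{U_a}F)|^2}{|x-y|^2}.
\]
The Lipschitz constants of $F$, $\cL F$ and $\rD_{U_a}F$ are bounded by a multiple of $\|F\|_{C^3}$. So $R$ is a continuous quadratic map from the separable space $C^3(M,\cE)$ to the Banach space of bounded continuous functions off the diagonal.

The function $u_t=\EE|\delta\Phi_t|^2$ satisfies the backward equation $\partial_tu_t=\cL u_t=\EE\,\cL|\delta\Phi_t|^2$. Therefore
\[
\int_0^T\EE\,R(\Phi_t)\,dt=\frac{u_T-u_0}{|x-y|^2}\leq-\frac12 .
\]
The left side is a Bochner integral, so it lies in the closure of the convex cone generated by the range of $R$. As $R(cF)=c^2R(F)$, there are finitely many maps $F_1,\dots,F_l$ with $\sum_{i=1}^lR(F_i)\leq-1/3$. Approximate them in $C^3$ by restrictions of polynomial maps, and let $F_0$ be a small positive multiple of the inclusion. We may then assume $\sum_{i=0}^lR(F_i)\leq-1/4$. The map $F=(F_0,\dots,F_l)$ is a real-analytic embedding, and
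\begin{equation}\label{eq:pair}
\cL|F(x)-F(y)|^2\leq-\tfrac14|x-y|^2 .
\end{equation}

Let $M'=F(M)$ and $y_i=F(x_i)$. At a critical point of $\Psi$, the term $L_W\Psi$ vanishes, and $L_{U_a}^2\Psi$ is the Hessian of $\Psi$ on the vector $(U_a(x_i))_i$. By \eqref{eq:pair}, the sum of these Hessians is at most $-\frac14\sum_{ij}w_{ij}|x_i-x_j|^2$. This is negative unless the state is a consensus, which proves 1.

The system in 2 is the negative gradient flow of the real-analytic function $\Psi/2$ on a compact real-analytic manifold. Every trajectory converges to a critical point \cite{Lojasiewicz}. Consider a critical point at which the Hessian has a negative eigenvalue. By the center-stable manifold theorem \cite[Theorem III.7]{Shub}, it has a neighbourhood in which the points whose forward orbit stays there lie on a submanifold of positive codimension. Countably many such neighbourhoods cover all these critical points. The initial states converging to one of them thus lie in a countable union of preimages of null sets under the flow. With 1, this proves 2.
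\end{proof}

\begin{remark}
The manifold of orthonormal $d$-frames in $\mathbb C^r$ is $2$-connected whenever $d<r$, so Theorem \ref{thm:chordal} applies to all these Stiefel manifolds. For their standard embedding, the corresponding result of \cite{MB} assumes $2r\geq3d$. Our embedding is not explicit, and we have no bound on its dimension.
\end{remark}

\section{Conclusion}
We have shown that weighting a metric operator by the exponential of a Morse function removes all stable critical points of area and energy, except in the degrees where the Morse function has critical points. Together with the theory of minimal Morse functions, this gives converses to the classical obstructions.

Three cases remain. In dimension four, Theorem \ref{thm:index} still holds, but the required Morse functions are not known to exist in general. For area on manifolds that are not simply connected, Theorem \ref{thm:index} gives a sufficient condition that we have not shown to be necessary. Finally, the hypothesis $\pi_2(M)=0$ in Theorem \ref{thm:chordal} is not necessary, as the round two-sphere shows \cite{MTG}. We do not know whether that theorem holds for every simply connected closed manifold.

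\end{document}
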